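# Branched coverings of the 3-sphere over Cantor sets

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION

A *branched covering* is a continuous open map $f:M\to N$, with discrete fibers, between manifolds of the same dimension. Its *branch set* $B_f$ consists of the points where $f$ is not a local homeomorphism. For example, the quotient map of a 3-manifold by a finite group of orientation preserving diffeomorphisms is a branched covering, and its branch set is a graph. This is the setting of the Orbifold Theorem [BP], [BLP], which is proved by deforming cone structures along the image of that graph. If the group only acts by homeomorphisms, the singular set can be wild, but by Smith theory it is still a union of curves (cf. [Par]).

This article shows that, in the absence of a group, the branch set need not contain any curve.

**Theorem 1.** *Let $M$ be a closed connected orientable 3-manifold and $d$ a positive integer. There is a branched covering $f:M\to S^3$ of degree $d$ whose branch set is a Cantor set if and only if $d\geq 6$.*

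*Remarks.* (1) Our maps are totally ramified: each point of the Cantor set $f(B_f)$ has exactly one preimage.

(2) The bound is local. If a branched covering between 3-manifolds has a totally disconnected branch set, then its local degree at every branch point is at least 6.

The branch set of a branched covering of $n$-manifolds has dimension at most $n-2$ ([Che], [Väi]). The conjecture of Church and Hemmingsen, which goes back to their paper [CH] of 1960, asserts that equality holds whenever the branch set is non-empty. It fails for $n\geq 5$ by the double suspension theorem of Edwards and Cannon [Can]. In dimension 3 it amounts to the question whether a branch set can be a Cantor set, which was put forward again by Heinonen [Hei]. To our knowledge the conjecture had remained open in dimensions 3 and 4.

The closest earlier results are the following. Heinonen and Rickman [HR] iterated the extension theorem of Berstein and Edmonds [BE] to obtain branch sets that contain a wild Cantor set, together with curves. Aaltonen and Pankka [AP] proved that a counterexample must have perfect local monodromy, and settled the conjecture for local multiplicity at most 3.

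Theorem 1 and its suspensions disprove the conjecture in the two remaining dimensions.

**Corollary 1.** *For every $n\geq 3$ there is a branched covering $S^n\to S^n$ whose branch set has dimension $n-3$.*

The construction also applies to the cyclic coverings studied in [BP].

**Corollary 2.** *Let $f:M\to N$ be a cyclic covering of closed orientable 3-manifolds, of odd degree $p\geq7$, totally ramified along a non-empty link. Then $f$ is a uniform limit of branched coverings whose branch sets are Cantor sets.*

We obtain our maps as limits of PL coverings of a special kind.

**Definitions.** Let $f:M\to N$ be a PL branched covering of degree $d$ between closed connected oriented 3-manifolds, and put $L=f(B_f)$. We say that $f$ is *ternary* if $L$ is a disjoint union of circles and trivalent graphs, each point of $L$ has exactly one ramified preimage, and near this preimage $f$ is:

- over an edge or a circle, the 3-fold cyclic branched covering;
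- over a vertex, the cone on the 4-sheeted covering $S^2\to S^2$ with three branch points, each having a 3-cycle as monodromy.

A connected open set $G\subset N$ is *full* if the monodromy group of $G-L$ contains the alternating group $A_d$. A *piece* is a compact connected PL 3-submanifold $V\subseteq N$ with full interior, such that $V\cap L\neq\emptyset$ and $\partial V\cap L=\emptyset$.

The main result of the paper is the following.

**Theorem 2.** *Let $f:M\to N$ be a ternary covering of degree $d\geq6$, and let $V_1,\dots,V_s$ be disjoint pieces whose union contains $L$. Then there is a totally ramified branched covering $g:M\to N$ of degree $d$ whose branch set is a Cantor set. Moreover $g^{-1}(V_i)=f^{-1}(V_i)$ for every $i$, and $g=f$ outside these sets.*

The proof has two ingredients. The first is a pair of local moves, analogous to Montesinos' move for simple coverings. They allow us to cut an edge of $L$, without changing $M$, as soon as five sheets are available.

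The second makes the preimages of the resulting fragments small, which requires all $d$ sheets to come together. We cut an edge using $d-1$ sheets, and choose the position of the cut in the remaining sheet independently. This reproduces the mechanism by which Bing [Bin] shrank the double of the horned ball, and the counting in Lemma 3.3 of Chapter IV is adapted from his. It also accounts for the number $6=5+1$.

To reach an arbitrary $M$ we realize Dehn surgery by a change of the branch locus, as Montesinos did for 3-fold coverings [Mon]. We do not know whether a quasiregular map can have a Cantor branch set.

The paper is arranged as follows. Chapter I describes the local moves and states two subdivision results, Theorems A and B. Chapter II derives from them all the statements above. Theorem A is proved in Chapter III and Theorem B in Chapter IV.

## CHAPTER I. TERNARY COVERINGS

From now on $f:M\to N$ is a ternary covering of degree $d\geq6$ with branch graph $L$. Circles of $L$ are counted as edges. All constructions are PL, except for the final limit. Auxiliary arcs and graphs are taken in general position, so they are embedded and avoid any previously chosen graph, except where they are required to meet it.

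### 1. Basic definitions

Let $a$ be an arc that meets $L$ only at an endpoint $y$. The $d$ lifts of $a-\{y\}$ are the *sheets* over $a$. The *support* of $y$ along $a$ is the set of sheets that end at the ramified point over $y$. It has three elements if $y$ is interior to an edge, and four if $y$ is a vertex.

Let $G\subset N$ be connected and open, and let $G'$ be a component of $f^{-1}(G)$ of degree $k\geq5$. We say that $G$ is *alternating on $G'$* if the monodromy of $G-L$ induces at least $A_k$ on the sheets of $G'$. This property is carried by a finite graph in $G-L$.

**Lemma 1.1.** *Suppose that $G$ is alternating on $G'$. Let $o\in G-L$, and let $y\in L\cap G$ have its ramified preimage in $G'$. Then every set of sheets of $G'$ over $o$, of the appropriate size, is the support of $y$ along some arc from $o$ to $y$ in $G$.*

*Proof.* The group $A_k$ is transitive on 3-element subsets and on 4-element subsets. Precede an arbitrary arc by a suitable loop. ∎

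We shall also use the standard fact that a transitive permutation group generated by 3-cycles is the alternating group.

A *modification of $f$ over an open set $G$* is a ternary covering $f_1:M\to N$ such that, for some compact $K\subset G$, we have $f_1^{-1}(K)=f^{-1}(K)$, and $f_1=f$ outside this set. We usually keep the names $f$ and $L$ after a modification.

### 2. Local moves

Let $U\subset N$ be a ball with boundary transverse to $L$, such that only one component $U'$ of $f^{-1}(U)$ is ramified. Let $W\to U$ be another covering with ternary local models, having over $\partial U$ the same branch points and the same monodromy as $U'$. The two boundary coverings are isomorphic, so we can glue in $W$ in place of $U'$. If $U'$ and $W$ are both balls, the gluing map extends to a homeomorphism $W\to U'$, and the result is a modification of $f$.

Here is one choice of $W$. Suppose that $\partial U$ has four branch points, separated into two pairs by a simple closed curve whose monodromy is a 3-cycle. Suppose also that the two 3-cycles of each pair move exactly four sheets together. Span the curve by a disk with one branch point, and cone off the coverings of the two resulting spheres. We call this the *H-filling* along the curve. Its branch graph has two vertices, one for each pair, joined by an edge.

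A *stem* is an arc that meets $L$ exactly at its two endpoints, both interior to edges.

**Lemma 2.1.** *Let $U$ be a thin regular neighborhood of a stem whose two supports share exactly one sheet. Each of the following changes of the two arcs of $L\cap U$ is realized by a modification that alters $f$ only on $U'$:*

(a) *(splice) their four ends are reconnected in either of the two other ways;*

(b) *(rung) their ends remain connected as before, and the two arcs are joined by a new edge.*

*Proof.* The five sheets in the two supports form a tree, so $U'$ is a ball. Write $U=D^2\times I$ with the stem horizontal and the two arcs vertical. The upward direction on each arc can be chosen at will. We number the sheets so that the meridians have monodromies
$$x=(123),\qquad y=(345).$$
We compose from right to left, so that $c=xy=(12345)$.

(a) A half twist of the two arcs changes the pair $(x,y)$ into $(xyx^{-1},x)$, and a full twist conjugates it by $c$. Since $c^2xc^{-2}=y$, after five half twists the second entry is $y$. The product is still $c$, so the first entry is $x$. Hence the braid with five half twists defines the same covering of $\partial U$ as the trivial braid. Its covering space is a ball, because each level is covered by a disk. This braid exchanges the two upper ends. Reversing the direction of one arc gives the other reconnection.

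(b) A standard system of loops on $\partial U$ has monodromies $(x^{-1},x,y,y^{-1})$, where the first two loops surround the ends of the first arc. A full twist of the two middle loops gives another standard system, with monodromies
$$(132),\quad(234),\quad(451),\quad(354).$$
We have $(132)(234)=(134)$ and $(451)(354)=(143)$. Take the H-filling along the curve that separates the first two points from the last two. Over one half it consists of two balls, with sheets $\{1,2,3,4\}$ and $\{5\}$. Over the other half it consists of two balls, with sheets $\{1,3,4,5\}$ and $\{2\}$. These four balls are glued along three disks in the pattern of a tree, so their union is a ball. ∎

A *surgery disk* is a disk $D\subset N$ that meets $L$ transversally in two points, such that their meridians move exactly four sheets together and the monodromy of $\partial D$ is a 3-cycle. The ramified component $A(D)$ of $f^{-1}(D)$ has Euler characteristic $0$ and two boundary curves. It is an annulus, and we regard it as a framed knot.

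**Lemma 2.2.** *The manifold obtained from $M$ by surgery on $A(D)$ is a ternary covering of $N$ of degree $d$. The covering changes only over a thin neighborhood of $D$.*

*Proof.* Over $U=D\times I$, replace $A(D)\times I$ by the H-filling along $\partial D\times\{\frac12\}$. This filling consists of two balls glued along two disks. It is a solid torus with meridians $\partial A(D)\times\{\frac12\}$. ∎

### 3. Subdivision of pieces

A *subdivision* of a piece $V$ is a modification of $f$ over $\operatorname{int}V$, together with finitely many disjoint pieces of the new covering, which lie in $\operatorname{int}V$ and contain the new graph $L\cap V$. The next two theorems provide control in the target and in the source respectively.

**Theorem A.** *For every $\varepsilon>0$, each piece has a subdivision into at least two pieces, all of diameter less than $\varepsilon$.*

**Theorem B.** *Let $P_0$ and $P_1$ be disjoint closed surfaces in $M$. Each piece has a subdivision in which the preimage of every new piece misses $P_0$ or misses $P_1$.*

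## CHAPTER II. PROOF OF THE MAIN THEOREMS

In this chapter we take Theorems A and B for granted. We prove Theorem 2 first, then construct the coverings to which it is applied, and finally establish the lower bound on the degree.

### 1. Proof of Theorem 2

Given $\varepsilon>0$, choose finitely many pairs of nested balls in $M$, of diameter less than $\varepsilon$, such that the inner balls cover $M$. A connected set of diameter at least $\varepsilon$ meets both boundary spheres of some pair. The preimage of a piece is connected, because its monodromy is transitive. Apply Theorem B successively for all these pairs of spheres, and then apply Theorem A. We obtain a subdivision in which all pieces and all their preimages have diameter less than $\varepsilon$.

Iterating, we get ternary coverings $f_k$ and finite families $\mathcal V_k$ of disjoint pieces, starting from $f$ and $V_1,\dots,V_s$. For $V\in\mathcal V_k$, the set $V^*=f_l^{-1}(V)$ does not depend on $l\geq k$. For $k\geq1$, both $V$ and $V^*$ have diameter less than $1/k$. Outside the sets $V^*$ we have $f_l=f_k$.

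Therefore the sequence $f_k$ converges uniformly to a map $g$. This map is onto, and $g^{-1}(V)=V^*$ for every piece $V$ of every generation. The sets
$$C=\bigcap_k\bigcup_{V\in\mathcal V_k}V,\qquad B=\bigcap_k\bigcup_{V\in\mathcal V_k}V^*$$
are Cantor sets, because each piece contains at least two pieces of the next generation.

Over a neighborhood of a point outside $C$, the map $g$ agrees with some $f_k$ and is an unramified $d$-sheeted covering. A point $y\in C$ is the intersection of a nested sequence $W_k\in\mathcal V_k$. Its only preimage is the point $b=\bigcap_k W_k^*$. The sets $W_k^*$ form a neighborhood basis at $b$, and their images $W_k$ are neighborhoods of $y$. Thus $g$ is open at $b$. It is not injective on any $W_k^*$, so $B_g=B$. ∎

### 2. Ternary coverings of the 3-sphere

**Proposition 2.1.** *For every $d\geq6$, every closed connected orientable 3-manifold $M$ is a ternary covering of $S^3$ of degree $d$.*

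*Proof.* We begin with $M=S^3$. Write $\{1,\dots,d\}=S_0\cup\dots\cup S_k$, where $S_0$ has four elements, and every other $S_i$ has three or four elements and meets $S_0\cup\dots\cup S_{i-1}$ in exactly one. This is possible because $d-4\geq2$.

Let $U$ be a ball, viewed as a regular neighborhood of a star with $k+1$ arms. At the end of the $i$-th arm place an unknotted proper arc if $|S_i|=3$, and an unknotted proper tripod if $|S_i|=4$. The complement of these arcs and tripods has free fundamental group, so there is a ternary covering of $U$ with supports $S_i$ along the arms. The preimage of the star is a tree, hence the covering space is a ball. Doubling gives a ternary covering $f:S^3\to S^3$. It has a vertex, and its monodromy group is $A_d$.

In general, $M$ is obtained by surgery on a link in $S^3$ with even framings [Kap], say with $n$ components. By Lemma 2.2, it suffices to find disjoint surgery disks $D_1,\dots,D_n$ such that the annuli $A(D_i)$ form this framed link.

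Take $n$ small concentric spheres around a vertex of $L$. In each of them take a disk $D_i$ containing two of the three branch points. These are surgery disks. Each $A(D_i)$ lies in a 2-sphere, so its framing is $0$. We view $D_i$ as a narrow band along a stem $a_i$. The core of $A(D_i)$ is the union of the two lifts of $a_i$ that belong to both supports. Let $K$ be the link formed by these cores.

*Claim. Every crossing change of $K$ can be realized by changing the disks $D_i$, so that the framings remain even.*

A crossing change is a finger move along an arc $\gamma'$ with both ends on $K$. In general position, $\gamma=f(\gamma')$ is embedded, misses $L$, and meets the bands only at its ends. Exactly one other lift $\gamma''$ of $\gamma$ starts on $K$.

Suppose that $\gamma''$ also ends on $K$. Insert in $\gamma$ a detour around an edge of $L$, whose support contains the sheet of $\gamma''$ but not that of $\gamma'$ (Lemma 1.1, Chapter I). This changes $\gamma'$ only by an isotopy in the complement of $K$, and it changes the endpoint of $\gamma''$. Only two points of the last fiber lie on $K$, and one of them is the endpoint of $\gamma'$. Thus we may assume that $\gamma''$ does not end on $K$.

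Now push one band along $\gamma$ and through the other. Along $\gamma'$ this performs the crossing change, and along $\gamma''$ it moves $K$ by an isotopy. Each framing changes by $0$ or $\pm2$. This proves the claim.

We can therefore give $K$ any link type. Finally, a full twist of the band $D_i$ adds a twist of the same sign to both of its lifts along $K$. It changes the framing by $\pm2$, so all even framings occur. ∎

### 3. The lower bound

The first half of the next argument is due to Aaltonen and Pankka [AP].

**Proposition 3.1.** *Let $g$ be a branched covering between 3-manifolds such that $B_g$ is totally disconnected. Then the local degree $k$ at any point $b\in B_g$ is at least $6$.*

*Proof.* We use the following standard facts ([CH], [Väi]). Let $D_r$ be a small open ball around $g(b)$, and let $U_r$ be the component of its preimage containing $b$. The sets $U_r$ form a neighborhood basis at $b$, and $g:U_r\to D_r$ is proper. This map is a $k$-sheeted covering over the complement of $C_r=g(B_g\cap U_r)$, with $k\geq2$. Both $C_r$ and its preimage $E_r\subset U_r$ are relatively closed and zero-dimensional.

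By Alexander duality, removing a closed zero-dimensional set from a 3-manifold changes neither $H_0$ nor $H_1$. Hence the monodromy group of $D_r-C_r$ is transitive and perfect. These groups decrease with $r$, so for small $r$ they are equal to a fixed group $\Gamma$.

The stabilizer $H\subset\Gamma$ of a sheet is the image of $\pi_1(U_r-E_r)$ for every small $r$. If $r'$ is much smaller than $r$, then $U_{r'}$ lies in a ball inside $U_r$. Thus $H_1(U_{r'}-E_{r'})\to H_1(U_r-E_r)$ is zero, and $H$ is perfect too.

The only non-trivial perfect permutation group of degree at most 5 is $A_5$. Its stabilizer $A_4$ is not perfect. Hence $k\geq6$. ∎

### 4. Proof of Theorem 1 and of its corollaries

*Proof of Theorem 1.* The condition $d\geq6$ is necessary by Proposition 3.1. Conversely, take the covering of Proposition 2.1. Its monodromy group is transitive and is generated by meridians, which are 3-cycles. Hence $S^3$ is a piece, and Theorem 2 applies. ∎

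*Proof of Corollary 1.* Take $M=S^3$ and suspend the map $n-3$ times. The branch set is the $(n-3)$-fold suspension of a Cantor set. ∎

*Proof of Corollary 2.* Over a thin tube around each component of the link, $f$ has the form $(z,t)\mapsto(z^p,t)$. Replace $z^p$ by a branched covering of the disk with the same boundary values and with monodromies $(123),(345),\dots,(p-2\ \,p-1\ \,p)$. We get a ternary covering close to $f$, for which every short section of a tube is full.

By the remark at the end of Chapter III, after a further small change the branch graph lies in disjoint pieces of small diameter. Theorem 2 moves the image of a point by at most this diameter. ∎

## CHAPTER III. CUTTING THE BRANCH GRAPH

We now combine the moves of Chapter I to cut an edge of $L$, and we deduce Theorem A.

### 1. The Cutting Lemma

A *lollipop* is a graph formed by a loop and an arc attached to it at one vertex. The other end of the arc is the *end* of the lollipop.

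**Lemma 1.1 (Cutting Lemma).** *Let $p$ be interior to an edge of $L$. Let $G$ be a connected open neighborhood of $p$ that is alternating on the component $G'$ containing the ramified point over $p$. There is a modification over $G$, which alters $f$ only in $G'$, with the following effect. A short arc of $L$ around $p$ is removed, and two disjoint lollipops in $G$ are attached by their ends, one at each endpoint of this arc. The set $G$ remains alternating on $G'$.*

*Proof.* Fix a finite graph in $G-L$ that carries the monodromy, and make both moves below away from it.

By Lemma 1.1 of Chapter I, two points of the short arc can be joined in $G$ by a stem whose supports share exactly one sheet. Make a rung move along it. The two new vertices are now joined by two edges, whose ramified lifts lie in $G'$. Join these edges by a second stem of the same kind, and splice them so that each vertex acquires a loop. ∎

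A *witness* at a point $z\in L$ is a finite connected graph $\Gamma$ with $\Gamma\cap L=\{z\}$, such that $\Gamma-\{z\}$ is connected and its monodromy group contains $A_d$. A full open set contains a witness at each of its points on $L$. Conversely, every connected open neighborhood of a witness is full.

Let $V$ be a piece and $Z$ a finite set of points interior to edges of $L\cap V$. A *segment* is the closure of a component of $(L\cap V)-Z$.

**Corollary 1.2.** *Suppose that $Z$ meets every component of $L\cap V$. Let $G_z\subset\operatorname{int}V$ be disjoint full open neighborhoods of the points $z\in Z$. Then $V$ has a subdivision with one piece for each segment. This piece lies in any prescribed neighborhood of the union of the segment and the sets $G_z$ at its ends. The covering is modified only over the sets $G_z$.*

*Proof.* Apply the Cutting Lemma at each $z\in Z$. The components of the new graph correspond to the segments. Each of them meets a set $G_z$ at one of its ends, and this set is still full. Attach to each component a witness in such a set, all these witnesses being disjoint, and take thin regular neighborhoods. ∎

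### 2. Stars covered by trees

The next lemma will be used in Chapter IV.

**Lemma 2.1.** *Let $G$ be a full open set and $R\subset G$ an arc interior to an edge of $L$. Let $a$ be an arc from a point $o\in G-L$ to a point $v\in L-R$, meeting $L$ only at $v$. After at most one rung move in $G$ between two points of $R$, the arc $a$ is an arm of a star $T$ centered at $o$ such that:*

(i) *the other arms lie in $G$ and meet $L$ only at their ends, which are on $R$;*

(ii) *$f^{-1}(T)$ is a tree;*

(iii) *every connected open neighborhood of $T$ is full.*

After a rung move, $R$ stands for the modified arc together with its rung.

*Proof.* Let $S_0$ be the support of $v$. Since $d-|S_0|\geq2$, we can cover the sheets by sets $S_0,\dots,S_k$ such that each $S_i$ with $i\geq1$ meets the union of the preceding ones in exactly one sheet. We can take $|S_i|=3$ for all $i\geq 1$, with at most one exception of size 4. If the exception occurs, create a vertex on $R$ by a rung move, away from $a$ and from a graph carrying the monodromy of $G$.

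Lemma 1.1 of Chapter I provides arms with supports $S_1,\dots,S_k$. The intersection pattern of the $S_i$ gives (ii). The meridians at the ends of the arms are 3-cycles that generate a transitive group, which gives (iii). ∎

### 3. Proof of Theorem A

Cover $\operatorname{int}V$ by finitely many connected open subsets $O_i$ of diameter less than $\varepsilon/3$. We first make all of them full.

By Lemma 1.1 of Chapter I, there are disjoint stars in $\operatorname{int}V$, one for each $i$, whose arms end on $L$ with supports $\{1,2,3\},\{1,2,4\},\dots,\{1,2,d\}$. Their thin regular neighborhoods are disjoint balls $U_i$ with full interiors. Choose a homeomorphism $h$, compactly supported in $\operatorname{int}V$, such that $h(U_i)\subset O_i$ for all $i$. After replacing $f$ by $h\circ f$, every $O_i$ is full.

Now choose $Z$ meeting every component of $L\cap V$, so that there are at least two segments and all have diameter less than $\varepsilon/3$. At the points of $Z$ choose disjoint witnesses, each inside some $O_i$. Apply Corollary 1.2 to thin neighborhoods of these witnesses. ∎

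*Remark.* If the $O_i$ are already full, then $h$ is not needed. In that case $f$ is modified only over disjoint sets of diameter less than $\varepsilon$.

## CHAPTER IV. SHRINKING IN THE SOURCE

The goal of this chapter is to prove Theorem B. We record how the lifts of an edge cross $P_0$ and $P_1$ by words in two letters. Section 2 describes three operations on these words, and Section 3 uses them to separate the two letters.

### 1. Words and free points

Fix a piece $V$ and put $P=P_0\cup P_1$. Besides modifying $f$ over $\operatorname{int}V$, we allow ourselves to move $P$ by homeomorphisms compactly supported in $f^{-1}(\operatorname{int}V)$. This is harmless. If $h$ is the composition of these homeomorphisms and $f_1$ solves the problem for $h(P)$, then $f_1\circ h$ solves it for $P$.

We keep $P$ transverse to $f^{-1}(L)$ and to the lifts of all auxiliary arcs. A crossing with $P_j$ is called a *letter* $j$, so an oriented arc in $M$ spells a *word* in $0$ and $1$. We write $\bar w$ for the word $w$ read backwards. A *run* is a maximal subword of equal letters.

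**Definitions.** A set $X\subset V$ is *clear* if $f^{-1}(X)$ misses $P$. It is *monochrome* if $f^{-1}(X)$ misses $P_0$ or misses $P_1$. A point of $L\cap V$ is *free* if it has a clear witness in $\operatorname{int}V$. Equivalently, it lies in a clear full open subset of $\operatorname{int}V$.

We shall gradually *mark* free points interior to edges. They form a finite set $Z$, which divides $L\cap V$ into segments. A *strand* is a segment that is an arc between two marked points and contains no vertex. A strand has one ramified lift and $d-3$ *plain* lifts. The $d$ sheets over a close parallel arc spell the same words as these lifts, with three sheets following the ramified one.

**Proposition 1.1.** *After modifying $f$ and moving $P$, there is a finite set $Z$ of free points, meeting every component of $L\cap V$, such that all segments are monochrome.*

*Proof of Theorem B from Proposition 1.1.* Choose disjoint clear witnesses at the points of $Z$, and apply Corollary 1.2 of Chapter III to disjoint clear neighborhoods of them. ∎

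Each change made below takes place over a thin neighborhood of a finite graph that avoids the marked points. By general position it also avoids their witnesses, so *marked points stay free*. Likewise, the words of the segments that are not mentioned do not change.

We move $P$ in two ways.

*Sliding.* The letters on a lift of a strand can be moved to arbitrary positions in its interior, keeping their order. The isotopy is supported in a thin tube around that lift, so different lifts are treated independently.

*Pushing off a tree.* Let $Y\subset f^{-1}(\operatorname{int}V)$ be a tree with a root outside $P$. Take a crossing of $Y$ with $P$ that has no other crossing beyond it. We remove it by pushing a small disk of $P$ over a thin regular neighborhood of the part of $Y$ beyond it. Repeating this with thinner and thinner neighborhoods makes $P$ disjoint from $Y$. The new letters on $f^{-1}(L)$ obey the following rule.

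$(*)$ *On each branch of $f^{-1}(L)$ that leaves $Y$ at a point $q$, the new letters lie close to $q$. Read away from $q$, they spell the former word of the path in $Y$ from the root to $q$. There are no other new letters.*

### 2. Three operations

**Lemma 2.1 (Freeing a point).** *Let $G$, $R$, $a$, $o$ and $v$ be as in Lemma 2.1 of Chapter III, inside $\operatorname{int}V$, with $G$ clear. Then $v$ can be made free. New letters appear only over $R$ and over the branches at $v$, and any new vertices are free.*

*Suppose in addition that a sheet $\alpha$ over $a$, outside the support of $v$, spells $u$ from $o$ to $v$, and that the other sheets carry only the letter $j$. Then the lifts in the sheet $\alpha$ of the branches at $v$ acquire the word $u$, read away from $v$. All other new letters are equal to $j$.*

*Proof.* Complete $a$ to the star $T$ of that lemma, and push $P$ off the tree $f^{-1}(T)$. A thin neighborhood of $T$ is now clear and full, so the ends of $T$ are free. A new vertex that is not on $T$ was created inside $G$, and it has a clear witness disjoint from $T$.

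For the second assertion, root the tree at the point over $o$ in the sheet $\alpha$. The lift of $a$ in this sheet is a terminal arc of the tree, and the rest of the tree carries only the letter $j$. Apply $(*)$. ∎

**Lemma 2.2 (Shifting a letter).** *Let $e$ be an oriented strand, and suppose that the word of one of its lifts ends with $j$. We can delete this letter and append $j$ to the words of all the other lifts. This creates one additional segment, which is monochrome.*

*Proof.* Let $z$ be the terminal point of $e$ and $G$ a clear full neighborhood of $z$. Choose $v\in e$ with $[v,z]\subset G$, and an arc $R$ between $v$ and $z$. Lemma 2.1 of Chapter III gives a star $T\subset G$ with one end at $v$ and the others on $R$.

Let $Y$ be the union of $f^{-1}(T)$ and the part of the given lift that starts just before its last letter and ends over $v$. Root $Y$ at this starting point, and push $P$ off $Y$. Then $v$ is free, and we mark it. By $(*)$, every other lift of $e$ receives a letter $j$ just before $v$. The remaining new letters are also equal to $j$, and they lie over the new segment between $v$ and $z$. ∎

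**Lemma 2.3 (Pushing a finger).** *Let $p$ be a clear interior point of a strand $e$, and let $z$ be an endpoint of $e$. Number the sheets along a fixed arc parallel to $e$, and let $u_i$ be the word of the $i$-th sheet from $p$ to $z$. Let $S$ be a set of three sheets whose words $u_i$ are empty. Then a modification produces:*

(i) *a new strand, whose ramified word is empty and whose plain words are $\bar u_iu_i$, for $i\notin S$;*

(ii) *a clear loop based next to $p$, whose monodromy is a 3-cycle on $S$.*

*The strand $e$ is shortened slightly at $z$ and keeps its words. Any other new segment is clear.*

*Proof.* Mark two points of $e$ close to $z$, so that they bound a short strand $R$ inside a clear full open set $G$. Take an arc $a$ that starts on $R$, runs in $G$, and then follows the parallel arc until it ends next to $p$. By Lemma 1.1 of Chapter I, we can arrange that the support of its initial point is $S$.

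Let $U$ be a thin regular neighborhood of $a$, and let $U'$ be the ramified component of $f^{-1}(U)$. Then $U'$ misses $P$. Let $h$ be a homeomorphism of $U$, fixed on $\partial U$, that pulls the arc $L\cap U$ into a finger running along $a$ and back. Replace $f$ by $h\circ f$ on $U'$ only.

The ramified lift of the finger lies in $U'$. Its plain lifts follow the other lifts of $a$ out and back. This gives (i).

For (ii), take a small loop that enters $U$ near the tip and encircles one side of the finger. It permutes the three sheets of $U'$ cyclically. Every point of its preimage lies in $U'$ or close to $f^{-1}(p)$, so the loop is clear. ∎

### 3. Separating the letters

In the next three lemmas, to *replace* a strand by a family of strands means to obtain this finite family in its place, together with finitely many monochrome segments.

**Lemma 3.1.** *Every strand can be replaced by a strand whose ramified word is empty.*

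*Proof.* Apply Lemma 2.2 to the letters of the ramified lift, one after the other. ∎

**Lemma 3.2.** *A strand with empty ramified word and $k\geq2$ non-empty plain words can be replaced by strands with empty ramified word and fewer than $k$ non-empty plain words.*

*Proof.* Choose a sheet $\alpha$ with a non-empty word, and an interior point $p$ of the strand. Slide the letters of $\alpha$ so that they come before $p$, and all other letters so that they come after $p$.

From the initial endpoint, push fingers to $p$ whose loops generate the alternating group on the sheets other than $\alpha$. From the terminal endpoint, push one finger whose support consists of $\alpha$ and two of the three ramified sheets. Lemma 2.3 applies in both cases. Together, the clear loops generate $A_d$. Hence $p$ is free, and we mark it.

The first half of the strand and the first fingers each have one non-empty word. The second half and the last finger each have $k-1$. All their ramified words are empty. ∎

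**Definition.** A strand has *rank at most $n$* if there are a letter $j$ and a plain lift $\alpha$ such that all other lifts carry only the letter $j$, and the word of $\alpha$ has at most $n$ runs of the letter $1-j$.

A strand of rank at most $0$ is monochrome. A strand whose only non-empty word is plain has finite rank. The following lemma is the heart of the proof.

**Lemma 3.3.** *For $n\geq1$, a strand of rank at most $n$ can be replaced by strands of rank at most $n-1$.*

*Proof.* Let $e$ be the strand and $w$ the word of $\alpha$. We may assume that $j=0$ and that $w$ has exactly $n$ runs of $1$'s. By Lemma 2.2 we may also assume that $w$ ends with $1$, since shifting its final $0$'s only adds $0$'s to the other words.

The word $0w$ then has $2n$ runs. Write $w=w_1w_2$, where $w_2$ consists of the last $n$ runs. Then:

(1) The word $0w_1\bar w_10$ has $2n-1$ runs, and it begins and ends with $0$. Hence $w_1\bar w_1$ has $n-1$ runs of $1$'s.

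(2) The word $\bar w_2w_2$ has $2n-1$ runs, and it begins and ends with $1$. Hence it has $n-1$ runs of $0$'s.

Choose an interior point $p$ of $e$. Slide the letters of $\alpha$ so that $w_1$ comes before $p$ and $w_2$ comes after $p$. Slide the letters of all other lifts so that they come before $p$.

*Step 1: fingers.* The $d-1$ sheets other than $\alpha$ carry no letter after $p$. From the terminal endpoint, push fingers to $p$ whose loops generate the alternating group on these sheets. Each finger has just one non-empty word, namely $\bar w_2w_2$ on the plain lift $\alpha$. By (2), it has rank at most $n-1$, with $j=1$.

*Step 2: the cut.* Join the loops to $p$, and let $G$ be a thin clear neighborhood of the resulting graph. One component of $f^{-1}(G)$ is the sheet $\alpha$, which maps homeomorphically onto $G$. The set $G$ is alternating on the other component, whose degree is $d-1\geq5$.

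Apply the Cutting Lemma at $p$. The first half of $e$ now ends at a vertex $v_1$ carrying a loop, and the second half begins at a vertex $v_2$ carrying a loop. The sheet $\alpha$ is still unramified over $G$. No letter has been created, because $G$ is clear.

*Step 3: freeing $v_1$.* Mark off a short clear strand $R$ at the initial endpoint of $e$, inside a clear full open set. Let $a$ be an arc that starts in this open set, runs close to the first half of $e$, and continues inside $G$ to $v_1$. Its sheet $\alpha$ spells $w_1$, and its other sheets carry only $0$'s.

Apply Lemma 2.1, and mark a point on each of the three branches at $v_1$, so close to $v_1$ that the tripod they bound is clear. The segment $R$ receives only $0$'s, so it is monochrome. The first half of $e$ and the loop at $v_1$ become strands. Each of them spells $w_1\bar w_1$ on its plain lift $\alpha$ and carries only $0$'s on its other lifts. By (1), both have rank at most $n-1$.

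*Step 4: freeing $v_2$.* Proceed in the same way from the terminal endpoint of $e$. This time the sheet $\alpha$ over $a$ spells $\bar w_2$, and the other sheets carry no letter. The second half of $e$ and the loop at $v_2$ become strands whose only non-empty word is $\bar w_2w_2$, on the plain lift $\alpha$. By (2), both have rank at most $n-1$. ∎

### 4. Proof of Proposition 1.1

Apply Lemma 2.1 of Chapter III with $G=\operatorname{int}V$, and push $P$ off the resulting tree. This produces a first free point, and hence a free point interior to an edge, which we mark.

Using Lemma 2.1, with arcs $R$ near this point, free successively each vertex of $L\cap V$ and a point on each circle. The vertices created along the way are already free, so the process is finite. As soon as a vertex is free, mark three points around it that bound a clear tripod. Mark also two free points on each circle.

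Now $Z$ meets every component of $L\cap V$, and every segment is a clear tripod or a strand. Apply Lemma 3.1 to each strand. Then apply Lemma 3.2 repeatedly, until every segment is monochrome or is a strand of finite rank. Finally, induction on the rank with Lemma 3.3 leaves only monochrome segments.

This proves Proposition 1.1, and with it Theorem B. ∎
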